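\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\hyp}{hyp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Sharp Periodic Growth and Tail Entropy of Analytic Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that almost every real-analytic self-map of a compact manifold,
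in the sense of prevalence, has at most $\exp\{(\htop+o(1))n\}$ points of
period $n$. This holds in every dimension, and for surface diffeomorphisms
the growth rate equals the topological entropy $\htop$. In the analytic
category, this solves Arnold's problem on the growth of periodic points as
formulated by Kaloshin and Hunt, whose bound is $\exp(Cn^{1+\delta})$.
We also prove that every analytic map has tail entropy
$O(1/\log(1/\varepsilon))$ at scale $\varepsilon$. This order is optimal.
It removes a factor $\log\log(1/\varepsilon)$ from the bound of Yomdin,
Burguet--Liao--Yang and Binyamini--Novikov.

Both results come from a covering bound for the orbits of a sequence of
holomorphic maps. We place the orbits on a complex manifold and compare its
total volume with its volume in small balls. To bound the total volume, we
count the zeros of a holomorphic system at which the Jacobian is not small.
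\end{abstract}

\noindent\emph{MSC:} 37C35, 37B40, 37C20, 32C30.\\
\emph{Keywords:} periodic points, prevalence, tail entropy, analytic maps,
Lelong's inequality.

\section{Introduction}\label{sec:intro}

Let $M$ be a compact connected real-analytic manifold of dimension $d\geq1$,
without boundary. By \citet{Morrey1958}, we may regard $M$ as an analytic
submanifold of some $\R^k$, contained in the ball $\{|x|\leq1/2\}$.
Distances are Euclidean. For a smooth map $f:M\to M$, put
\[
 d_n(x,y)=\max_{0\leq j\leq n}|f^jx-f^jy|,\qquad
 B_n(x,\varepsilon)=\{y\in M:d_n(x,y)\leq\varepsilon\}.
\]
Let $s_n(\delta,E)$ be the largest size of a subset of $E$ whose points are
at mutual $d_n$-distance greater than $\delta$. The topological entropy and
the tail entropy at scale $\varepsilon$ \citep{Bowen1972,Misiurewicz1976} are
\begin{align*}
 \htop(f)&=\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n\log s_n(\delta,M),\\
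 h^*(f,\varepsilon)&=\lim_{\delta\to0}\limsup_{n\to\infty}\frac1n
   \log\sup_{x\in M}s_n\bigl(\delta,B_n(x,\varepsilon)\bigr).
\end{align*}
The second quantity bounds the entropy that is missed when orbits are
observed at resolution $\varepsilon$. We also use
\[
 \Lambda(f)=\lim_{n\to\infty}\frac1n\log_+\max_x\norm{D_xf^n},
 \qquad \Fix(f^n)=\{x:f^nx=x\},
\]
where $\log_+t=\log\max\{1,t\}$. A point $x\in\Fix(f^n)$ is hyperbolic if
$D_xf^n$ has no eigenvalue of modulus one.

\citet{AM1965} show that, for a dense set of smooth maps, the number of
isolated periodic points grows at most exponentially. \citet{Bowen1978}
asks whether the growth rate generically equals $\htop$. In the sense of
Baire category the answer is no, since superexponential growth is locally
generic \citep{Kaloshin2000}. Arnold asks for exponential growth with
probability one \citep[see][]{Arnold2004}. \citet{KH2007} formulate this
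problem in terms of prevalence. They give the bound $\exp(Cn^{1+\delta})$,
for each $\delta>0$, for prevalent $C^r$ diffeomorphisms with $r>1$.
To our knowledge, no exponential bound for prevalent maps was known when
$d\geq2$, even in the analytic category.

A second question concerns the decay of $h^*(f,\varepsilon)$. For
$C^\infty$ maps it tends to zero with $\varepsilon$
\citep{Yomdin1987,Buzzi1997}. For analytic maps, the best previous bound is
\begin{equation}\label{eq:old}
 h^*(f,\varepsilon)\leq C_f\,
 \frac{\log\log(1/\varepsilon)}{\log(1/\varepsilon)}.
\end{equation}
This rate was found for surfaces by \citet{Yomdin1991}, and was established
in all dimensions by \citet{BLY2015} together with \citet{BN2019}. The known
analytic examples reach only the order $1/\log(1/\varepsilon)$. We solve
Arnold's problem for analytic maps, with the exponent in Bowen's question,
and we determine the optimal order in \eqref{eq:old}.

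We first describe the random maps. Fix $\rho>0$ so small that the
nearest-point projection $\pr$ onto $M$ is an analytic submersion near the
closed tube $\mathcal T=\{v:\operatorname{dist}(v,M)\leq2\rho\}$. Fix
numbers $a_j$ such that, for some $A<\infty$,
\begin{equation}\label{eq:weights}
 \exp\{-A(1+j)^A\}\leq a_j\leq\frac{\rho}{2^k\sqrt k},\qquad j\geq0.
\end{equation}
Let $\omega_\alpha$, $\alpha\in\mathbb Z_{\geq0}^k$, be independent and
uniform on $[-1,1]^k$. For an analytic map $\varphi:M\to\R^k$ with values
within distance $\rho$ of $M$, define
\begin{equation}\label{eq:random}
 \xi_\omega(x)=\sum_\alpha a_{|\alpha|}\,\omega_\alpha x^\alpha,
 \qquad f_\omega=\pr\circ(\varphi+\xi_\omega):M\to M.
\end{equation}
The series converges on the open unit polydisc, and $|\xi_\omega|\leq\rho$
on $M$. So $f_\omega$ is analytic. In particular, $\varphi$ may be any
analytic self-map of $M$, and the perturbation may be taken entire and
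arbitrarily small. The law of $\xi_\omega$ does not depend on $\varphi$.
A property that holds almost surely for every $\varphi$ is thus prevalent
in the sense of \citet{HSY1992}, with $\pr$ used to pass from the linear
space of maps into $\R^k$ to maps into $M$. \citet{KH2007} use product
measures of the same kind.

\begin{theorem}\label{thm:main}
For every $\varphi$ as above and almost every $\omega$, all periodic points
of $f_\omega$ are hyperbolic, each set $\Fix(f_\omega^n)$ is finite, and
\begin{equation}\label{eq:main}
 \limsup_{n\to\infty}\frac1n\log_+\#\Fix(f_\omega^n)\leq\htop(f_\omega).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:surface}
Let $d=2$, let $\varphi$ be an analytic diffeomorphism of $M$, and let
$\sup_ja_j$ be sufficiently small. Then every $f_\omega$ is a
diffeomorphism, and equality holds in \eqref{eq:main} almost surely.
\end{corollary}

\begin{theorem}\label{thm:tail}
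Every analytic map $f:M\to M$ satisfies
\begin{equation}\label{eq:tail}
 \limsup_{\varepsilon\to0}\;\log(1/\varepsilon)\,h^*(f,\varepsilon)
 \leq(4\log2)\,d\,\Lambda(f).
\end{equation}
For every $d\geq1$, some analytic self-map $f$ of the $d$-torus has
$\Lambda(f)>0$ and
\begin{equation}\label{eq:tail-lower}
 \liminf_{\varepsilon\to0}\;\log(1/\varepsilon)\,h^*(f,\varepsilon)
 \geq\tfrac12(\log2)\,d\,\Lambda(f).
\end{equation}
\end{theorem}

Thus the constant in \eqref{eq:tail} is within a factor $8$ of the best
possible one in every dimension. Our proofs use analyticity throughout.
They do not settle the prevalence problem for $C^r$ or $C^\infty$ maps.

\subsection{Proof strategy and relation to earlier work}

Our starting point is the method by which \citet[Lemmas~2.3 and~2.4]{WL2026}
remove a logarithm from the bracketing entropy of polynomials. They need to
cover a set of real evaluation vectors in a space of large dimension. They
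place the set on a complex variety of small dimension and compute the volume
of that variety. A ball centered on the variety contains a definite amount
of this volume, so the resulting covering bound does not involve the ambient
dimension.

We apply this comparison to orbits. Cut time into $m$ blocks of length
$N\approx\log(1/\varepsilon)/(2\Lambda(f))$. After rescaling, the orbit of
a point of $B_n(x,\varepsilon)$ becomes a vector in $\C^{d(m+1)}$. These
vectors lie on a complex manifold $\Gamma$ of dimension $d$. We show that
the volume of $\Gamma$ is at most $4^{dm}$, up to a polynomial factor in
$m$. Each block then contributes at most $d\log4$ to the entropy, which
gives \eqref{eq:tail}.

For holomorphic self-maps of compact K\"ahler manifolds, bounding entropy by
the volume of the orbit manifold is the idea of \citet{Gromov2003}. In his
setting, as in that of Wang and Li, the volume is determined by cohomology.
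A real-analytic map has only a local complexification, so no such formula is
available. Nor does the size of a holomorphic system bound the number of its
isolated zeros \citep{CS1972}. The new step is to note that only zeros with
Jacobian at least one matter for the volume, and to count those zeros.
For the count we combine two known tools. One is the Bezoutian determinant
\citep[see][]{SS1975}. The other is the fact that a small perturbation of
the identity matrix has large rank \citep[see][]{Alon2009}.

The proofs of \eqref{eq:old} use smooth parametrizations of semialgebraic
sets. Their order of smoothness is about $\log(1/\varepsilon)$, and each
block costs a power of this order. That cost is the source of the iterated
logarithm. \citet{BLY2015} show by non-analytic examples that their
estimates are optimal in larger classes of $C^\infty$ maps. They also obtain
the order $1/\log(1/\varepsilon)$ for multimodal interval maps. Our argument
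uses no parametrization theorem.

The same count of zeros applies to periodic orbits. It shows that, for
\emph{every} analytic map, the periodic points with
$|\det(I-D_xf^n)|\geq\exp(-e^{o(n)})$ grow at rate at most $\htop(f)$
(Theorem~\ref{thm:periodic}). The closest earlier result that we know is due
to \citet{Burguet2020}. It treats $C^\infty$ surface diffeomorphisms and
periodic points whose Lyapunov exponents are bounded away from zero. Some
nondegeneracy is necessary, since analytic maps can have superexponential
growth \citep{Asaoka2017}. In finite smoothness, \citet{Berger2021} finds
locally generic finite-parameter families with superexponential growth at
every parameter. That result concerns a notion of typicality different from
prevalence.

It remains to show that random maps have no extremely degenerate periodic
points. Here we follow the scheme of \citet{KH2007}: induction on the
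period, separate treatment of orbits with close returns, and polynomial
interpolation along the other orbits. An earlier quantitative Kupka--Smale
theorem is due to \citet{Yomdin1985}. Kaloshin and Hunt deduce their count
from the separation of periodic points, and so need a delicate bound on
hyperbolicity. Theorem~\ref{thm:periodic} lets us use a much weaker bound,
which we prove in full in Section~\ref{sec:periodic}.

\section{Orbit covering via complex geometry}\label{sec:cover}

Write $\D_R^P=\{z\in\C^P:\max_a|z_a|<R\}$. We use $|\cdot|$ for the
Euclidean norm and $\norm{\cdot}$ for the operator norm.

\begin{theorem}[Orbit covering]\label{thm:cover}
Let $m\geq0$, $L\geq2$ and $P=d(m+1)$. Suppose that
\begin{equation}\label{eq:blocks}
 F_i:\D_{8L}^d\to\C^d\ \text{ is holomorphic and }\ \norm{DF_i}\leq L-1,
 \qquad 0\leq i<m.
\end{equation}
Set
\[
 \mathcal O=\{(z_0,\ldots,z_m)\in\overline{\D_1^P}:
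   z_{i+1}=F_i(z_i)\text{ for }0\leq i<m\}.
\]
For $0<\eta\leq1$, a subset of $\mathcal O$ whose points are at mutual
Euclidean distance at least $\eta$ has at most
\[
 2(16P)^d\,4^P\,\eta^{-2d}
\]
elements.
\end{theorem}

The bound does not depend on $L$, and the exponent of $\eta$ does not depend
on $m$.

\subsection{Zeros with large Jacobian}

\begin{lemma}[Counting nondegenerate zeros]\label{lem:zeros}
Let $L\geq1$, and let $G=(G_1,\ldots,G_P):\D_{8L}^P\to\C^P$ be holomorphic
with $|\nabla G_a|\leq L$ for every $a$. For every integer $\kappa\geq0$,
\[
 \#\{z\in\D_2^P:G(z)=0,\ |\det DG(z)|\geq2^{-\kappa}\}
 \leq\binom{2P+\kappa}{P}.
\]
\end{lemma}

\begin{proof}
For $z,w\in\D_{8L}^P$, define
\[
 H(z,w)=\int_0^1DG\bigl(w+t(z-w)\bigr)\,dt,\qquad
 \Delta(z,w)=\det H(z,w).
\]
Then $G(z)-G(w)=H(z,w)(z-w)$. Hence $\Delta(z,w)=0$ whenever $z$ and $w$ are
distinct zeros of $G$, while $\Delta(z,z)=\det DG(z)$. Each row of $H$ has
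norm at most $L$, so $|\Delta|\leq L^P$ by Hadamard's inequality.

Expand $\Delta(z,w)=\sum_{j\geq0}\Delta_j(z,w)$, where $\Delta_j$ is a
homogeneous polynomial of degree $j$ in $z$. For $z\in\D_2^P$, the function
$t\mapsto\Delta(tz,w)$ is holomorphic on $|t|<4L$. Cauchy's estimate gives
$|\Delta_j(z,w)|\leq L^P(4L)^{-j}$. Put $K=P+\kappa$ and
$\widetilde\Delta=\sum_{j\leq K}\Delta_j$. Since $L\geq1$ and $K\geq P$,
\begin{equation}\label{eq:truncation}
 |\Delta(z,w)-\widetilde\Delta(z,w)|
 \leq\frac{L^P(4L)^{-K}}{4L-1}\leq\frac{4^{-P-\kappa}}{3},
 \qquad z,w\in\D_2^P.
\end{equation}

The polynomials of degree at most $K$ on $\C^P$ form a space of dimension
$Q=\binom{2P+\kappa}{P}\leq2^{2P+\kappa}$. Suppose that the set in the lemma
contains distinct points $z^0,\ldots,z^Q$. The matrix $(\Delta(z^a,z^b))$ is
diagonal, and its least singular value is at least $2^{-\kappa}$. By
\eqref{eq:truncation}, its distance in operator norm from
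$(\widetilde\Delta(z^a,z^b))$ is at most
\[
 (Q+1)\frac{4^{-P-\kappa}}{3}\leq\frac23\,2^{-\kappa}.
\]
So $(\widetilde\Delta(z^a,z^b))$ has rank $Q+1$. But each of its columns
lists the values at $z^0,\ldots,z^Q$ of a polynomial of degree at most $K$.
Its rank is therefore at most $Q$, a contradiction.
\end{proof}

\subsection{The complex orbit manifold}

In the setting of Theorem~\ref{thm:cover}, let
\[
 \Gamma=\{(z_0,\ldots,z_m)\in\D_2^P:
   z_{i+1}=F_i(z_i)\text{ for }0\leq i<m\}.
\]
This is a closed complex submanifold of $\D_2^P$ of dimension $d$, possibly
empty or disconnected, and it contains $\mathcal O$. A point of $\Gamma$ is
determined by $z_0$. Thus $\Gamma$ is the image of a holomorphic embedding
$\Phi(z_0)=(z_0,F_0(z_0),\ldots)$ defined on an open set $U\subseteq\D_2^d$.

\begin{lemma}[Volume of the orbit manifold]\label{lem:volume}
We have
\[
 \Vol_{2d}(\Gamma)\leq2\binom Pd(4\pi)^d\,4^P.
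\]
\end{lemma}

\begin{proof}
For a set $I$ of $d$ among the $P$ coordinates, let $\Phi_I:U\to\D_2^d$
consist of those components of $\Phi$, and put $J_I=\det D\Phi_I$. By the
Cauchy--Binet formula,
\begin{equation}\label{eq:binet}
 \Vol_{2d}(\Gamma)=\int_U\det(D\Phi^*D\Phi)=\sum_I\int_U|J_I|^2.
\end{equation}
Fix $I$. The region where $|J_I|<1$ contributes at most
$\Vol_{2d}(\D_2^d)=(4\pi)^d$. The real Jacobian of $\Phi_I$ is $|J_I|^2$, so
the area formula gives
\begin{equation}\label{eq:area}
 \int_{\{|J_I|\geq1\}}|J_I|^2
 =\int_{\D_2^d}\#\{z_0\in U:\Phi_I(z_0)=c,\ |J_I(z_0)|\geq1\}\,dc.
\end{equation}

For fixed $c$, consider the map
\[
 G(z)=\bigl(z_1-F_0(z_0),\ \ldots,\ z_m-F_{m-1}(z_{m-1}),\ z_I-c\bigr)
\]
from $\D_{8L}^P$ to $\C^P$. By \eqref{eq:blocks}, each component has
gradient of norm at most $L$. Each $z_0$ counted in \eqref{eq:area} gives a
zero $z=\Phi(z_0)$ of $G$ in $\D_2^P$.

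To compute the Jacobian at this zero, let $S$ be the $P\times P$ identity
matrix with its first $d$ columns replaced by $D\Phi(z_0)$. Then
$\det S=1$. The first $dm$ components of $G\circ\Phi$ vanish identically, so
\[
 DG(z)\,S=\begin{pmatrix}0&Y\\ D\Phi_I(z_0)&*\end{pmatrix},
\]
where $Y$ is lower triangular with ones on the diagonal. Hence
$|\det DG(z)|=|J_I(z_0)|\geq1$. By Lemma~\ref{lem:zeros} with $\kappa=0$,
the integrand on the right of \eqref{eq:area} is at most $4^P$. Each of the
$\binom Pd$ terms in \eqref{eq:binet} is therefore at most
$(4\pi)^d(1+4^P)$.
\end{proof}

\subsection{Comparison of volumes}

We use Lelong's inequality \citep{Lelong1957}; see also
\citet[Chapter~III, Section~5]{Demailly2012}. Let $\Gamma$ be a closed
$d$-dimensional complex submanifold of an open subset of $\C^P$. If
$v\in\Gamma$ and this open set contains the ball $\{|z-v|<r\}$, then
\begin{equation}\label{eq:lelong}
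 \Vol_{2d}\bigl(\Gamma\cap\{|z-v|<r\}\bigr)\geq\frac{\pi^d}{d!}\,r^{2d}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Take $J$ points of $\mathcal O$ at mutual distance at least $\eta$. The open
balls of radius $\eta/2$ about them are disjoint and contained in $\D_2^P$.
By \eqref{eq:lelong} and Lemma~\ref{lem:volume},
\[
 J\,\frac{\pi^d}{d!}\Bigl(\frac\eta2\Bigr)^{2d}
 \leq2\binom Pd(4\pi)^d\,4^P.
\]
Since $d!\binom Pd\leq P^d$, the theorem follows.
\end{proof}

\section{Local covering of Bowen balls}\label{sec:local}

Throughout this section, $f:M\to M$ is analytic and $\lambda>\Lambda(f)$ is
fixed. Constants depend only on $M$, $f$ and $\lambda$. With the constant
$C_1$ of Lemma~\ref{lem:rescale} below, put
\[
 N(\varepsilon)=\left\lfloor\frac{\log(1/\varepsilon)-C_1}{2\lambda}\right\rfloor.
\]

\begin{proposition}[Covering at all smaller scales]\label{prop:local}
If $N(\varepsilon)\geq1$, then for all $x\in M$, $n\geq1$ and
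$0<\delta\leq1$,
\begin{equation}\label{eq:local}
 s_n\bigl(\delta,B_n(x,\varepsilon)\bigr)
 \leq C_d\,n^d\,4^{dn/N(\varepsilon)}\,\delta^{-2d},
\end{equation}
where $C_d$ depends only on $d$.
\end{proposition}

We first bring the dynamics into the form \eqref{eq:blocks}.

\begin{lemma}[Rescaled block maps]\label{lem:rescale}
There is a constant $C_1$ with the following property. Suppose that
$N=N(\varepsilon)\geq1$. Let $x\in M$, and let $0=t_0<\cdots<t_m\leq n$ be
integers with $t_{i+1}-t_i\leq N$. Then there are $L\geq2$, maps $F_i$
satisfying \eqref{eq:blocks}, and an injective map
$y\mapsto(z_0(y),\ldots,z_m(y))$ from $B_n(x,\varepsilon)$ to $\mathcal O$
such that:
\begin{enumerate}
\item[(a)] For $0\leq i\leq m$, $0\leq l\leq N$ and
$y,y'\in B_n(x,\varepsilon)$,
\[
 |f^{t_i+l}y-f^{t_i+l}y'|\leq|z_i(y)-z_i(y')|.
\]
\item[(b)] If $t_m=n$ and $x,y\in\Fix(f^n)$, then $z_m(y)=z_0(y)$, and the
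matrix $DF_{m-1}(z_{m-1}(y))\cdots DF_0(z_0(y))$ is conjugate to $D_yf^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Translate the charts of a finite analytic atlas. This gives, for each
$x\in M$, a chart $\chi_x$ with $\chi_x(0)=x$, defined on a ball in $\R^d$
of fixed radius. For a large constant $C_0\geq1$, each $\chi_x$ and its
inverse are $C_0$-Lipschitz, and the image of $\chi_x$ contains all points
of $M$ within distance $1/C_0$ of $x$. Write
\[
 f_{x,l}=\chi_{f^lx}^{-1}\circ f^l\circ\chi_x,\qquad\text{so that }f_{x,l}(0)=0.
\]
By compactness, the maps $f_{x,1}$ have uniformly bounded holomorphic
extensions to a complex ball of fixed radius.

Since $\lambda>\Lambda(f)$, there is $q\geq1$ with
$\norm{Df_{x,q}(0)}\leq\frac12e^{\lambda q}$ for all $x$. By Cauchy's
estimates, there is $r_0>0$ such that, on the complex ball $|u|<r_0$, the
maps $f_{x,l}$ with $l\leq q$ are holomorphic with uniformly bounded
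derivatives, and $\norm{Df_{x,q}}\leq e^{\lambda q}$. We take $r_0$ so small
that these maps send the real points of the ball into the chart domains.
For general $l$, compose $\lfloor l/q\rfloor$ maps of length $q$ and one
shorter map. If $|u|<r_0e^{-\lambda l}$, every factor is evaluated inside
the ball of radius $r_0$. After enlarging $C_0$, we obtain for all $x$ and
$l\geq0$ that
\begin{equation}\label{eq:extension}
 f_{x,l}\text{ is holomorphic on }\D^d_{e^{-\lambda l}/C_0},
 \quad\text{with }\norm{Df_{x,l}}\leq C_0e^{\lambda l},
\end{equation}
and that it represents $f^l$ at the real points of this polydisc.

Set $C_1=\log(16C_0^3)$. Then
\begin{equation}\label{eq:N}
 16C_0^3\,\varepsilon\,e^{2\lambda N}\leq1.
\end{equation}
Define $r=C_0\varepsilon$, $L=2C_0e^{\lambda N}$, and
\[
 F_i(z)=r^{-1}f_{f^{t_i}x,\;t_{i+1}-t_i}(rz),\qquad
 z_i(y)=r^{-1}\chi_{f^{t_i}x}^{-1}(f^{t_i}y).
\]
By \eqref{eq:N}, $8Lr\leq e^{-\lambda N}/C_0$. So \eqref{eq:extension} shows
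that $F_i$ is holomorphic on $\D^d_{8L}$ with $\norm{DF_i}\leq L/2\leq L-1$.
For $y\in B_n(x,\varepsilon)$, we have $|z_i(y)|\leq1$ and
$z_{i+1}(y)=F_i(z_i(y))$. The point $z_0(y)$ determines $y$.

By \eqref{eq:extension}, the left side in (a) is at most
$C_0^2e^{\lambda N}r\,|z_i(y)-z_i(y')|$, and $C_0^2e^{\lambda N}r\leq1$ by
\eqref{eq:N}. In (b), the same chart $\chi_x$ is used at times $0$ and $n$.
Both claims then follow from the definitions and the chain rule.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Apply Lemma~\ref{lem:rescale} with $t_i=iN$ and $m=\lfloor n/N\rfloor$.
Every integer in $[0,n]$ has the form $t_i+l$ with $i\leq m$ and
$0\leq l\leq N$. By (a), points at $d_n$-distance greater than $\delta$ are
sent to points of $\mathcal O$ at Euclidean distance greater than $\delta$.
Now apply Theorem~\ref{thm:cover} with $\eta=\delta$, noting that
$P=d(m+1)\leq d+dn/N\leq2dn$.
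\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:tail}]
By \eqref{eq:local}, $h^*(f,\varepsilon)\leq d\log4/N(\varepsilon)$. As
$\varepsilon\to0$, the ratio $\log(1/\varepsilon)/N(\varepsilon)$ tends to
$2\lambda$. Letting $\lambda$ decrease to $\Lambda(f)$ gives
\eqref{eq:tail}.
\end{proof}

\section{Periodic points and random perturbations}\label{sec:periodic}

\begin{theorem}[Growth of nondegenerate periodic points]\label{thm:periodic}
Let $f:M\to M$ be analytic. Let $\kappa_n$ be positive integers with
$\log\kappa_n=o(n)$, and set
\[
 X_n=\{y\in\Fix(f^n):|\det(I-D_yf^n)|\geq2^{-\kappa_n}\}.
\]
Then
\[
 \limsup_{n\to\infty}\frac1n\log_+\#X_n\leq\htop(f).
\]
\end{theorem}

\begin{proof}
Fix $\lambda>\Lambda(f)$ and $\tau>0$, and put $\varepsilon_n=e^{-\tau n}$.
For large $n$, divide $[0,n]$ into $m=\lceil n/N(\varepsilon_n)\rceil$
intervals with integer endpoints and lengths at most $N(\varepsilon_n)$.
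Since $N(\varepsilon_n)/n\to\tau/(2\lambda)$, the number $m$ stays bounded.

Let $x\in X_n$, and apply Lemma~\ref{lem:rescale} to
$B_n(x,\varepsilon_n)$ with these endpoints. On $\D_{8L}^{dm}$, consider the
cyclic system
\[
 G(z_0,\ldots,z_{m-1})=\bigl(z_{i+1}-F_i(z_i)\bigr)_{0\leq i<m},
 \qquad z_m:=z_0.
\]
Its components have gradients of norm at most $L$. Block elimination gives
\[
 |\det DG|=|\det(I-DF_{m-1}\cdots DF_0)|.
\]
By part (b) of the lemma, distinct points of $X_n\cap B_n(x,\varepsilon_n)$
give distinct zeros of $G$ in $\D_2^{dm}$ with $|\det DG|\geq2^{-\kappa_n}$.
Lemma~\ref{lem:zeros} yields, uniformly in $x$,
\[
 \#\bigl(X_n\cap B_n(x,\varepsilon_n)\bigr)
 \leq(2dm+\kappa_n)^{dm}=e^{o(n)}.
\]
The balls $B_n(x,\varepsilon_n)$ centered at a maximal
$\varepsilon_n$-separated subset of $X_n$ cover $X_n$. Hence
$\#X_n\leq e^{o(n)}s_n(\varepsilon_n,M)$.

Now fix $\varepsilon$ with $N(\varepsilon)\geq1$. Cover $M$ by at most
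$s_n(\varepsilon,M)$ balls $B_n(x,\varepsilon)$, and apply \eqref{eq:local}
to each with $\delta=\varepsilon_n$. This gives
\[
 s_n(\varepsilon_n,M)\leq
 s_n(\varepsilon,M)\,C_d\,n^d\,4^{dn/N(\varepsilon)}\,e^{2d\tau n}.
\]
The growth rate of $\#X_n$ is therefore at most
$\htop(f)+d\log4/N(\varepsilon)+2d\tau$. Let $\varepsilon\to0$ and
$\tau\to0$.
\end{proof}

We turn to the maps $f_\omega$ in \eqref{eq:random}. From now on, constants
depend only on $M$, $\rho$, $\varphi$ and the number $A$ in
\eqref{eq:weights}. The letter $C$ denotes such a constant and may change
from line to line.

\begin{proposition}[Almost sure hyperbolicity]\label{prop:hyp}
There is a constant $K$ such that, for almost every $\omega$, some
$T=T(\omega)<\infty$ satisfies
\[
 \min_{|\zeta|=1}|\det(\zeta I-D_xf_\omega^n)|
 \geq\exp\bigl\{-Te^{K\log^2(2n)}\bigr\}
\]
for all $n\geq1$ and $x\in\Fix(f_\omega^n)$.
\end{proposition}

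The proof also involves points that are only nearly periodic. Let $\Pi_x$ be
the orthogonal projection of $\R^k$ onto $T_xM$. Suppressing $\omega$, write
\[
 x_j=f_\omega^j(x),\qquad A_n(x)=D_xf_\omega^n\circ\Pi_x\in\R^{k\times k}.
\]
Then $A_{p+q}(x)=A_q(x_p)A_p(x)$. Since $M\subseteq\{|x|\leq1/2\}$, the
derivatives of $\xi_\omega$ of each fixed order are bounded on $M$,
uniformly in $\omega$. By the chain rule,
\begin{equation}\label{eq:lipschitz}
 \norm{A_n(x)}\leq e^{Cn},\qquad
 f_\omega^n\text{ and }A_n\text{ are $e^{Cn}$-Lipschitz on }M.
\end{equation}

For a $k\times k$ matrix $Y$, put
$\hyp(Y)=\min_{|\zeta|=1}|\det(\zeta I-Y)|$. If $x_n=x$, then $A_n(x)$ is
the direct sum of $D_xf_\omega^n$ and a zero block. In that case
$\hyp(A_n(x))$ is the minimum in Proposition~\ref{prop:hyp}. We will use
\begin{equation}\label{eq:hyp}
\begin{gathered}
 \hyp(Y^q)\geq\hyp(Y)^q,\\
 |\hyp(Y)-\hyp(Y')|\leq C(1+\norm Y+\norm{Y'})^{k-1}\norm{Y-Y'}.
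\end{gathered}
\end{equation}
The first inequality follows by factoring $\zeta I-Y^q$ over the $q$th roots
of $\zeta$. The second follows from multilinearity of the determinant.

\subsection{Orbits without close returns}

For $0<\delta,\gamma\leq1$, let $\mathcal E_n(\delta,\gamma)$ be the event
that some $x\in M$ satisfies
\begin{equation}\label{eq:bad}
 |x_i-x_j|\geq\delta\quad(0\leq i<j<n),\qquad
 |x_n-x|\leq\gamma,\qquad\hyp(A_n(x))\leq\gamma.
\end{equation}
By compactness of $M$, this event is closed in the product topology. We
estimate its probability with the following elementary bound.

\begin{lemma}[Preimages under a submersion]\label{lem:submersion}
Let $W\geq1$, and let $\Psi:[-1,1]^Q\to\R^s$ be a $C^1$ map whose derivative
is $W$-Lipschitz. Let $S$ be the set where $D\Psi$ has a right inverse of
norm at most $W$. For every compact $Z\subseteq\R^s$,
\[
 \Vol_Q\bigl(S\cap\Psi^{-1}(Z)\bigr)\leq(10\sqrt Q\,W^3)^Q\,\Vol_s(Z).
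\]
\end{lemma}

\begin{proof}
We may assume that $S$ is nonempty, so $s\leq Q$. Cover $S$ by at most
$(5\sqrt Q\,W^2)^Q$ balls of radius $1/(2W^2)$ with centers in $S$. Consider
one such ball, with center $u_0$, and let $V=(\ker D\Psi(u_0))^\perp$. We
have $|D\Psi(u_0)v|\geq|v|/W$ for $v\in V$. On the convex intersection of
the ball with the cube, $\norm{D\Psi-D\Psi(u_0)}\leq1/(2W)$. So, in this
intersection,
\[
 |\Psi(u)-\Psi(u')|\geq\frac{|u-u'|}{2W}\qquad\text{whenever }u-u'\in V.
\]
On each slice parallel to $V$, the preimage of $Z$ thus has $s$-dimensional
volume at most $(2W)^s\Vol_s(Z)$. The projection of the ball to $V^\perp$
has volume at most one. Apply Fubini's theorem and sum over the balls.
\end{proof}

\begin{lemma}[Probability of a degenerate orbit]\label{lem:prob}
There is a constant $C_2\geq1$ such that, for $n\geq1$ and
$0<\delta,\gamma\leq1$,
\[
 \Pp\bigl(\mathcal E_n(\delta,\gamma)\bigr)
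 \leq(2/\delta)^{C_2n^{C_2}}\,\gamma^{1/k}.
\]
\end{lemma}

\begin{proof}
Choose a $\gamma$-net of $M$ with at most $C\gamma^{-d}$ points. Let
$t=e^{Cn}\gamma$ with $C$ large. We may assume that $t\leq\delta/4$ and
$t\leq2^{-k}$, since otherwise the claimed bound exceeds one when $C_2$ is
large. By \eqref{eq:lipschitz} and \eqref{eq:hyp}, if \eqref{eq:bad} holds
at some point, then a nearest point $x$ of the net satisfies
\begin{equation}\label{eq:bad-net}
 |x_i-x_j|\geq\delta/2\quad(0\leq i<j<n),\qquad
 |x_n-x|\leq t,\qquad\hyp(A_n(x))\leq t.
\end{equation}
By a union bound, it suffices to show that, for each fixed $x$,
\begin{equation}\label{eq:goal}
 \Pp\{\text{\eqref{eq:bad-net} holds}\}\leq(2/\delta)^{Cn^C}\,t^{d+1/k}.
\end{equation}

Condition on the $\omega_\alpha$ with $|\alpha|\geq2n$. The remaining
parameters are uniform on $[-1,1]^Q$, where $Q\leq k(2n)^k$. For $y\in M$,
put
\[
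 v_\omega(y)=\varphi(y)+\xi_\omega(y)\in\R^k,\qquad
 E_\omega(y)=D_y\varphi\circ\Pi_y+D\xi_\omega(y)\in\R^{k\times k}.
\]
Define
\[
 \Psi(\omega)=(v_j,E_j)_{0\leq j<n},\qquad
 v_j=v_\omega(x_j),\quad E_j=E_\omega(x_j).
\]
The first two derivatives of $v_\omega(y)$ and $E_\omega(y)$ in
$(y,\omega)$ are uniformly bounded. By the chain rule, $D\Psi$ is
$e^{Cn}$-Lipschitz. The value of $\Psi$ determines the orbit and its
derivative:
\begin{equation}\label{eq:reconstruct}
 x_{j+1}=\pr(v_j),\qquad
 A_n(x)=\bigl(D\!\pr(v_{n-1})E_{n-1}\Pi_{x_{n-1}}\bigr)\cdots
        \bigl(D\!\pr(v_0)E_0\Pi_{x_0}\bigr).
\end{equation}

We first bound the volume of the bad values of $\Psi$. Let $R$ be a uniform
bound for the Frobenius norm of $E_\omega(y)$. Let $Z$ be the set of all
$(v_j,E_j)_{j<n}$ with $v_j\in\mathcal T$ and $\norm{E_j}_{\mathrm F}\leq R$
for which \eqref{eq:reconstruct}, with $x_0=x$, gives $|x_n-x|\leq t$ and
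$\hyp(A_n(x))\leq t$. The first inequality confines $v_{n-1}$ to a set of
volume at most $Ct^d$.

Next fix all variables except $E_0$, and write $E_0=\sigma E$ with
$\norm E_{\mathrm F}=1$ and $0\leq\sigma\leq R$. The eigenvalues of $A_n(x)$
are $\sigma\mu_1,\ldots,\sigma\mu_k$, where the $\mu_a$ do not depend on
$\sigma$. If $\hyp(A_n(x))\leq t$, then
$\bigl|\sigma|\mu_a|-1\bigr|\leq t^{1/k}\leq1/2$ for some $a$. This forces
$|\mu_a|\geq1/(2R)$. So $\sigma$ lies in a union of at most $k$ intervals,
each of length at most $4Rt^{1/k}$. Integrating in polar coordinates, and
then over the other variables, gives
\begin{equation}\label{eq:Z}
 \Vol(Z)\leq e^{Cn}\,t^{d+1/k}.
\end{equation}

We now construct a right inverse of $D\Psi(\omega)$ when the points
$x_0,\ldots,x_{n-1}$ are $\delta/2$-separated. Prescribe a variation
$(\dot v_j,\dot E_j)_{j<n}$ of norm at most one. Put $\dot x_0=0$ and
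$\dot x_{j+1}=D\!\pr(v_j)\dot v_j$, and define
\[
 c_j=\dot v_j-(D_{x_j}v_\omega)\dot x_j,\qquad
 Y_j=\dot E_j-(D_{x_j}E_\omega)\dot x_j.
\]
These have norm at most $C$. Suppose that a variation $\dot\xi$ of
$\xi_\omega$ satisfies $\dot\xi(x_j)=c_j$ and $D\dot\xi(x_j)=Y_j$ for all
$j<n$. By induction on $j$, it then produces the prescribed variation of
$\Psi$. Such a $\dot\xi$ is given by
\begin{gather*}
 \dot\xi(y)=\sum_{j<n}\ell_j(y)
 \Bigl[c_j+\bigl(Y_j-c_j\nabla\ell_j(x_j)^{\top}\bigr)(y-x_j)\Bigr],\\
 \ell_j(y)=\prod_{i<n,\ i\neq j}\frac{|y-x_i|^2}{|x_j-x_i|^2}.
\end{gather*}
Indeed, $\ell_j(x_j)=1$, and both $\ell_j$ and its gradient vanish at the
other nodes. The polynomial $\dot\xi$ has degree less than $2n$, depends
linearly on the prescribed variation, and has coefficients of size at most
$(2/\delta)^{Cn}$. Dividing the coefficients by $a_{|\alpha|}$ and using
\eqref{eq:weights}, we obtain a right inverse of norm at most
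$(2/\delta)^{Cn^C}$.

Lemma~\ref{lem:submersion} with $W=(2/\delta)^{Cn^C}$, together with
\eqref{eq:Z} and $Q\leq k(2n)^k$, proves \eqref{eq:goal}.
\end{proof}

\subsection{Close returns and induction on the period}

\begin{lemma}[Reduction to a shorter period]\label{lem:return}
There is a constant $C_3\geq0$ such that the following holds for every
$\omega$. Suppose that $|x_n-x|\leq\delta$, and that $|x_i-x_j|\leq\delta$
for some $0\leq i<j<n$. Then $n$ has a divisor $p\leq n/2$ with
\[
 |x_p-x|\leq e^{C_3n^2}\delta,\qquad
 \hyp(A_n(x))\geq\hyp(A_p(x))^{n/p}-e^{C_3n^2}\delta.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:lipschitz} and the triangle inequality,
\begin{equation}\label{eq:multiple}
 |x_{us}-x|\leq u\,e^{Cus}\,|x_s-x|,\qquad u\geq0,\ s\geq1.
\end{equation}
Put $l=j-i$. The map $f_\omega^{n-i}$ sends $(x_i,x_j)$ to $(x_n,x_{n+l})$,
and $f_\omega^l$ sends $(x,x_n)$ to $(x_l,x_{n+l})$. Therefore
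\[
 |x_l-x|\leq|x_l-x_{n+l}|+|x_{n+l}-x_n|+|x_n-x|\leq3e^{Cn}\delta.
\]
Let $p=\gcd(l,n)$. Since $l<n$, we have $p\leq n/2$. Write $ul=wn+p$ with
integers $1\leq u\leq n$ and $0\leq w\leq n$. Using \eqref{eq:multiple} with
$s=l$ and with $s=n$, we get
\[
 |x_p-x|\leq|x_p-x_{wn+p}|+|x_{ul}-x|\leq e^{Cn^2}\delta.
\]

Put $q=n/p$. By \eqref{eq:multiple}, $|x_{sp}-x|\leq e^{Cn^2}\delta$ for
$0\leq s<q$. In the product
\[
 A_n(x)=A_p(x_{(q-1)p})\cdots A_p(x_p)A_p(x),
\]
replace the factors by $A_p(x)$ one at a time. By \eqref{eq:lipschitz},
$\norm{A_n(x)-A_p(x)^q}\leq e^{Cn^2}\delta$, and both matrices have norm at
most $e^{Cn}$. The second claim now follows from \eqref{eq:hyp}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hyp}]
For $t\geq1/2$, put $b(t)=\exp\{K\log^2(2t)\}$. This function is increasing
and at least one, and $b(n)\geq(2n)^{K\log2}\,b(n/2)$ for $n\geq1$. Choose
$K$ so large that
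\[
 (2n)^{K\log2}\geq k\bigl(3C_2n^{C_2+2}+n\bigr),\qquad n\geq1.
\]
For an integer $T\geq C_3+1$, set
\[
 \gamma_n=\exp\{-Tb(n)\},\qquad\delta_n=\exp\{-2Tn^2b(n/2)\}.
\]
Then $\gamma_n\leq\delta_n$, and
\begin{equation}\label{eq:scales}
 e^{C_3n^2}\delta_n\leq\tfrac12\gamma_p^{\,n},\qquad1\leq p\leq n/2.
\end{equation}
Since $\log(2/\delta_n)\leq3Tn^2b(n/2)$, Lemma~\ref{lem:prob} gives
\[
 \Pp\bigl(\mathcal E_n(\delta_n,\gamma_n)\bigr)
 \leq\exp\Bigl\{Tb(n/2)\bigl[3C_2n^{C_2+2}-k^{-1}(2n)^{K\log2}\bigr]\Bigr\}
 \leq e^{-Tn}.
\]
The sum of these bounds over $n$ tends to zero as $T\to\infty$. So, almost
surely, there is a $T$ for which none of the events
$\mathcal E_n(\delta_n,\gamma_n)$ occurs. Fix such $\omega$ and $T$.

We prove by induction on $n$ that, for all $x\in M$,
\begin{equation}\label{eq:induction}
 |x_n-x|\leq\gamma_n\quad\Longrightarrow\quad\hyp(A_n(x))>\gamma_n.
\end{equation}
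Suppose that $|x_n-x|\leq\gamma_n$. If $|x_i-x_j|\geq\delta_n$ for all
$0\leq i<j<n$, the conclusion holds because
$\mathcal E_n(\delta_n,\gamma_n)$ does not occur. This covers $n=1$.
Otherwise, apply Lemma~\ref{lem:return} with $\delta=\delta_n$. By
\eqref{eq:scales}, the resulting divisor $p$ satisfies
$|x_p-x|\leq\gamma_p$. The induction hypothesis gives
$\hyp(A_p(x))>\gamma_p$. Using the lemma and \eqref{eq:scales} again,
\[
 \hyp(A_n(x))>\gamma_p^{\,n/p}-\tfrac12\gamma_p^{\,n}
 \geq\tfrac12\gamma_p^{\,n}\geq\delta_n\geq\gamma_n.
\]
This proves \eqref{eq:induction}. The proposition is the case $x_n=x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\omega$ as in Proposition~\ref{prop:hyp}. Every periodic point of
$f_\omega$ is hyperbolic. Each compact set $\Fix(f_\omega^n)$ therefore
consists of isolated points and is finite. Put
$\kappa_n=\lceil2Te^{K\log^2(2n)}\rceil$. Then
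$\log\kappa_n=O(\log^2n)=o(n)$, and
\[
 |\det(I-D_xf_\omega^n)|\geq2^{-\kappa_n}
 \qquad\text{for every }x\in\Fix(f_\omega^n).
\]
Theorem~\ref{thm:periodic}, applied to the analytic map $f_\omega$, gives
\eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surface}]
As $\sup_ja_j\to0$, the maps $f_\omega$ converge to $\varphi$ in $C^1$,
uniformly in $\omega$. They are thus diffeomorphisms when $\sup_ja_j$ is
small. By \citet{Katok1980}, every $C^2$ diffeomorphism $g$ of a compact
surface satisfies
\[
 \limsup_{n\to\infty}\frac1n\log_+\#\Fix(g^n)\geq\htop(g).
\]
Combine this with Theorem~\ref{thm:main}.
\end{proof}

\appendix
\section{Matching lower bound for the tail entropy}\label{sec:lower}

It is known that a quadratic fold can produce tail entropy of order
$1/\log(1/\varepsilon)$; see \citet{Yomdin1991} and \citet{BLY2015}. We work
out one example to obtain the constant in \eqref{eq:tail-lower}.

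Let $g(x)=\sin(\pi x)$ on the circle $\R/2\mathbb Z$. Since $|g'|\leq\pi$,
$g(0)=0$ and $g'(0)=\pi$, we have $\Lambda(g)=\log\pi$. On $[0,1]$, the map
$g$ has the two inverse branches
\[
 \psi_0(y)=\pi^{-1}\arcsin y,\qquad\psi_1(y)=1-\psi_0(y).
\]
On $[0,3/4]$, we have $0<\psi_0'\leq1/2$ and
$\psi_0(y)\leq\pi^{-1}y(1+y^2)$. Hence $\psi_0^N(y)\leq C\pi^{-N}$ on this
interval, with an absolute constant $C$. Also,
\[
 0<\bigl|\psi_s(1-u)-\tfrac12\bigr|=\pi^{-1}\arccos(1-u)\leq\sqrt u,
 \qquad0<u\leq1,\quad s\in\{0,1\}.
\]
Set $r_N=(C\pi^{-N})^{1/2}$, and take $N$ so large that $r_N\leq1/4$. The
two maps
\[
 \theta_s=\psi_s\circ\psi_1\circ\psi_0^N,\qquad s\in\{0,1\},
\]
are inverse branches of $g^{N+2}$. They send
$J=[\frac12-r_N,\frac12+r_N]$ onto disjoint compact subintervals of $J$.

Let $X$ be the union of the nonempty sets
$\bigcap_m\theta_{s_1}\circ\cdots\circ\theta_{s_m}(J)$ over all binary
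sequences $(s_m)$. For every $j\geq0$, the set $g^j(X)$ lies in one of the
intervals
\[
 J,\quad\psi_0(J),\quad\ldots,\quad\psi_0^N(J),\quad\psi_1(\psi_0^N(J)).
\]
Each has length at most $2r_N$. So any two orbits starting in $X$ stay
within $2r_N$ of each other forever. If two sequences differ in position
$i$, the corresponding orbits lie in different intervals $\theta_s(J)$ at
time $(i-1)(N+2)$. Thus $X$ contains $2^m$ points whose orbits are separated
by time $m(N+2)$, at a scale independent of $m$.

Now let $f=g\times\cdots\times g$ on the $d$-torus. Then
$\Lambda(f)=\log\pi$. The Euclidean distance of an embedding is comparable
to the product distance, so the set $X^d$ shows that
\[
 h^*(f,C'r_N)\geq\frac{d\log2}{N+2},
\]
where $C'$ depends only on the embedding. Given a small $\varepsilon$, take
the least $N$ with $C'r_N\leq\varepsilon$. Then
$N=2\log(1/\varepsilon)/\log\pi+O(1)$. Since $h^*(f,\varepsilon)$ is
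nondecreasing in $\varepsilon$, this proves \eqref{eq:tail-lower} and
completes the proof of Theorem~\ref{thm:tail}.

\begin{thebibliography}{99}
\small

\bibitem[Alon(2009)]{Alon2009}
Alon, N. (2009). Perturbed identity matrices have high rank: proof and
applications. \emph{Combin. Probab. Comput.} \textbf{18} 3--15.

\bibitem[Arnold(2004)]{Arnold2004}
Arnold, V. I. (2004). \emph{Arnold's Problems}. Springer, Berlin.

\bibitem[Artin and Mazur(1965)]{AM1965}
Artin, M. and Mazur, B. (1965). On periodic points.
\emph{Ann. of Math.} \textbf{81} 82--99.

\bibitem[Asaoka(2017)]{Asaoka2017}
Asaoka, M. (2017). Abundance of fast growth of the number of periodic points
in 2-dimensional area-preserving dynamics.
\emph{Comm. Math. Phys.} \textbf{356} 1--17.

\bibitem[Berger(2021)]{Berger2021}
Berger, P. (2021). Generic family displaying robustly a fast growth of the
number of periodic points. \emph{Acta Math.} \textbf{227} 205--262.

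\bibitem[Binyamini and Novikov(2019)]{BN2019}
Binyamini, G. and Novikov, D. (2019). Complex cellular structures.
\emph{Ann. of Math.} \textbf{190} 145--248.

\bibitem[Bowen(1972)]{Bowen1972}
Bowen, R. (1972). Entropy-expansive maps.
\emph{Trans. Amer. Math. Soc.} \textbf{164} 323--331.

\bibitem[Bowen(1978)]{Bowen1978}
Bowen, R. (1978). \emph{On Axiom A Diffeomorphisms}. CBMS Regional
Conference Series in Mathematics \textbf{35}. Amer. Math. Soc., Providence.

\bibitem[Burguet(2020)]{Burguet2020}
Burguet, D. (2020). Periodic expansiveness of smooth surface diffeomorphisms
and applications. \emph{J. Eur. Math. Soc.} \textbf{22} 413--454.

\bibitem[Burguet, Liao and Yang(2015)]{BLY2015}
Burguet, D., Liao, G. and Yang, J. (2015). Asymptotic $h$-expansiveness rate
of $C^\infty$ maps. \emph{Proc. Lond. Math. Soc.} \textbf{111} 381--419.

\bibitem[Buzzi(1997)]{Buzzi1997}
Buzzi, J. (1997). Intrinsic ergodicity of smooth interval maps.
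\emph{Israel J. Math.} \textbf{100} 125--161.

\bibitem[Cornalba and Shiffman(1972)]{CS1972}
Cornalba, M. and Shiffman, B. (1972). A counterexample to the
``transcendental Bezout problem''. \emph{Ann. of Math.} \textbf{96} 402--406.

\bibitem[Demailly(2012)]{Demailly2012}
Demailly, J.-P. (2012). \emph{Complex Analytic and Differential Geometry}.
Online book, Institut Fourier, Grenoble.

\bibitem[Gromov(2003)]{Gromov2003}
Gromov, M. (2003). On the entropy of holomorphic maps.
\emph{Enseign. Math.} \textbf{49} 217--235.

\bibitem[Hunt, Sauer and Yorke(1992)]{HSY1992}
Hunt, B. R., Sauer, T. and Yorke, J. A. (1992). Prevalence: a
translation-invariant ``almost every'' on infinite-dimensional spaces.
\emph{Bull. Amer. Math. Soc.} \textbf{27} 217--238.

\bibitem[Kaloshin(2000)]{Kaloshin2000}
Kaloshin, V. Yu. (2000). Generic diffeomorphisms with superexponential
growth of number of periodic orbits.
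\emph{Comm. Math. Phys.} \textbf{211} 253--271.

\bibitem[Kaloshin and Hunt(2007)]{KH2007}
Kaloshin, V. Yu. and Hunt, B. R. (2007). Stretched exponential estimates on
growth of the number of periodic points for prevalent diffeomorphisms I.
\emph{Ann. of Math.} \textbf{165} 89--170.

\bibitem[Katok(1980)]{Katok1980}
Katok, A. (1980). Lyapunov exponents, entropy and periodic orbits for
diffeomorphisms. \emph{Publ. Math. IH\'ES} \textbf{51} 137--173.

\bibitem[Lelong(1957)]{Lelong1957}
Lelong, P. (1957). Int\'egration sur un ensemble analytique complexe.
\emph{Bull. Soc. Math. France} \textbf{85} 239--262.

\bibitem[Misiurewicz(1976)]{Misiurewicz1976}
Misiurewicz, M. (1976). Topological conditional entropy.
\emph{Studia Math.} \textbf{55} 175--200.

\bibitem[Morrey(1958)]{Morrey1958}
Morrey, C. B. (1958). The analytic embedding of abstract real-analytic
manifolds. \emph{Ann. of Math.} \textbf{68} 159--201.

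\bibitem[Scheja and Storch(1975)]{SS1975}
Scheja, G. and Storch, U. (1975). \"Uber Spurfunktionen bei vollst\"andigen
Durchschnitten. \emph{J. Reine Angew. Math.} \textbf{278/279} 174--190.

\bibitem[Wang and Li(2026)]{WL2026}
Wang, X. and Li, Z. (2026). Sharp Hellinger risk of the multivariate
Gaussian NPMLE. arXiv:2611.31728.

\bibitem[Yomdin(1985)]{Yomdin1985}
Yomdin, Y. (1985). A quantitative version of the Kupka--Smale theorem.
\emph{Ergodic Theory Dynam. Systems} \textbf{5} 449--472.

\bibitem[Yomdin(1987)]{Yomdin1987}
Yomdin, Y. (1987). Volume growth and entropy.
\emph{Israel J. Math.} \textbf{57} 285--300.

\bibitem[Yomdin(1991)]{Yomdin1991}
Yomdin, Y. (1991). Local complexity growth for iterations of real analytic
mappings and semicontinuity moduli of the entropy.
\emph{Ergodic Theory Dynam. Systems} \textbf{11} 583--602.

\end{thebibliography}
\end{document}
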